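\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newenvironment{pf}{{\it Proof:}\quad}{\hfill$\Box$ \vskip 12pt}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\TT}{\mathcal T}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Alternating links and taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be an irreducible 3-manifold obtained by Dehn surgery on an alternating link. If the surgery is even, or lies outside an explicit set of density zero, then $Y$ has a co-orientable taut foliation if and only if it is not an L-space. The foliation is built from the Floer homology of $Y$.
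\end{abstract}
\maketitle

\section{Introduction}

A closed orientable 3-manifold always has a foliation, but it need not have a taut one. The classical obstructions are those of Novikov \cite{No}, and they vanish for hyperbolic manifolds. Roberts, Shareshian and Stein \cite{RSS} found hyperbolic manifolds without Reebless foliations by studying actions on leaf spaces. Jun \cite{Jun} found more among the surgeries on the $(-2,3,7)$-pretzel knot, and Calegari and Dunfield \cite{CD} treated the Weeks manifold. The question behind these papers is which manifolds have taut foliations.

Floer homology suggests an answer. Let $\F=\Z/2$. A rational homology sphere $Y$ is an \emph{L-space} if $\dim_\F\HF(Y)=|H_1(Y)|$. By \cite{OS,Bo,KR}, an L-space has no co-orientable taut foliation. The converse is the foliation part of the L-space conjecture \cite{BGW,Ju15}.

\begin{conj}\label{conj}
A closed, oriented, irreducible 3-manifold which is not an L-space has a co-orientable taut foliation.
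\end{conj}

This is known when $b_1>0$ \cite{Ga}, for graph manifolds \cite{BC,HRRW}, and for most of a large census \cite{Du}. Roberts \cite{Ro} constructed taut foliations in surgeries on many alternating knots. For links with several components the set of L-space surgeries can be complicated, and less is known. Two-bridge links are studied in \cite{Sa,SZ,LN}, and Massoni and Zung \cite{MZ} study the shape of the set of multislopes realized by foliations. In these works the foliations and the Floer groups are found separately and then compared. Here we derive the first from the second.

Let $L=L_1\cup\dots\cup L_n$ have a connected reduced alternating diagram with $c>0$ crossings. Let $Y$ be obtained by surgery on $L$ with coefficients $p_i/q_i$ in lowest terms, $q_i\ge1$. The linking matrix $\Lambda$ has diagonal entries $p_i/q_i$ and other entries $\lk(L_i,L_j)$. Let $\sigma$ be the least absolute value of an eigenvalue of $\Lambda$. Call the surgery \emph{even} if
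$$p_i\equiv q_i\sum_{j\ne i}\lk(L_i,L_j)\pmod 2\quad\text{for all }i.$$

\begin{thm}[\textbf{Main Theorem}]\label{main}
Suppose that the surgery is even, or that $\sigma\cdot\min_iq_i>c+n$. If $Y$ is irreducible, then $Y$ has a co-orientable taut foliation if and only if it is not an L-space.
\end{thm}

The inequality holds when all $|p_i/q_i|$ are large. It also holds on any compact set of multislopes missing the hypersurface $\det\Lambda=0$, once the denominators are large. The fractions $p/q$ with $|p|,q\le N$ have an absolutely continuous limiting distribution, so we obtain the following.

\begin{cor}
For every non-split alternating link, the proportion of surgeries with $|p_i|,q_i\le N$ for which Conjecture \ref{conj} holds tends to $1$ as $N\to\infty$.
\end{cor}

The Main Theorem follows from a criterion for arbitrary manifolds. Roughly, a cell decomposition is \emph{cancellation-free} if no cancellation can occur in the determinants which compute its Reidemeister torsion. The definition is in Section \ref{sec:cell}.

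\begin{thm}\label{criterion}
Let $Y$ be a rational homology sphere with a cancellation-free cell decomposition. If $Y$ is not an L-space, then some prime summand of $Y$ has a co-orientable taut foliation.
\end{thm}

We do not prove Conjecture \ref{conj} in general, and we prove nothing about left orders. Every link is a sublink of an alternating link \cite{Bl}, so the Main Theorem for all coefficients, including $\infty$, would be the whole conjecture.

The arguments of \cite{RSS,Jun} ask whether certain group elements move a point up, move it down or fix it, and they reach a contradiction in every case. We let Floer homology answer such questions. The complex of $Y\#-Y$ is cut into pieces indexed by signs on the edges of a triangulation, and pieces with contradictory signs are acyclic. For a non-L-space some nontrivial piece survives, and it yields a lamination. This part needs no hypothesis on the cell decomposition. Linear programming lets us choose the piece so that, in the cancellation-free case, the complement of the lamination is taut.

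Sign patterns were related to L-spaces by Levine and Lewallen \cite{LL}, and to foliations by Dunfield \cite{Du}. The closest construction is that of Li \cite{Li}, who uses a left order to split a branched surface in Heegaard genus two. Section \ref{sec:lam} follows his plan with Floer homology in place of the order. The modules of Section \ref{sec:floer} are a bordered form of the surgery mapping cone of Ozsv\'ath and Szab\'o, and are suggested by the curves of \cite{HRW}. Twisted homology as a certificate of tautness comes from \cite{FK}.

Section \ref{sec:cell} treats cell decompositions and alternating links. Section \ref{sec:floer} attaches Floer groups to signed graphs, and Section \ref{sec:opt} chooses the signs. The lamination is constructed in Section \ref{sec:lam}, and the proofs are completed in Section \ref{sec:fol}. Foliations are of class $C^0$. Until the last proof, $Y$ is a rational homology sphere and $H=H_1(Y)$.

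\section{Cell decomposition}\label{sec:cell}

By a \emph{cell decomposition} of $Y$ we mean one given by a handle decomposition whose Heegaard diagram has only disks as regions. Several 0-cells and 3-cells are allowed. Its barycentric subdivision $\TT$ is a triangulation, possibly with identifications, whose vertices are the cells. Orient each edge of $\TT$ towards the cell of larger dimension. An \emph{incidence} is an edge joining cells of consecutive dimensions.

Lift the cells to the maximal abelian cover. Each entry of the boundary matrix $\partial_d$ is then a sum of terms $\pm h$, $h\in H$, one for each incidence between the two cells. Choose square submatrices $S_d$ of $\partial_d$, $d=1,2,3$, such that every cell labels exactly one row or column among them. This is a $\tau$-chain in the sense of \cite{Tu}. A \emph{matching} is a set of incidences, each contributing to some $S_d$, which meets every cell exactly once. For a set $J$ of edges, let $\partial_d^J$ and $S_d^J$ be obtained by keeping only the terms which come from $J$.

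The decomposition is \emph{cancellation-free} if the $S_d$ can be chosen so that a matching exists and the following holds. Whenever $J$ contains a matching, there is a character $\chi:H\to\mathbb C^*$ with
\begin{equation}\label{eq:det}
\chi(\det S_d^J)\ne0\quad\text{for }d=1,2,3.
\end{equation}

\begin{prop}\label{alt}
A rational homology sphere obtained by a surgery as in the Main Theorem has a cancellation-free cell decomposition.
\end{prop}

\begin{pf}
The exterior of $L$ is a regular neighborhood of the Dehn complex. This has a vertex above the diagram, a vertex below it, an edge for each region and a square for each crossing. The link of each vertex is the dual graph of the diagram, which is connected. For each $i$ add a meridian disk $m_i$ of the filling solid torus and a 3-cell. This gives a cell decomposition of $Y$. Let $t_i$ be the class of the meridian of $L_i$ and $k_i$ that of the core of the filling. Note that $t_i$ is a power of $k_i$.

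Star the two regions adjacent to some edge of $L_1$. Let $S_1$ be given by the two vertices and the starred regions, $S_2$ by the other regions and the crossings, and $S_3$ by the $m_i$ and the 3-cells. Matchings exist, since those of $S_2$ are the Kauffman states \cite{Ka}.

Suppose that $J$ contains a matching. Up to units, $\det S_1^J$ is $1$ or $1-t_1$, and $\det S_3^J$ is a product of some of the $1-k_i$. So it suffices to find $\chi$ with $\chi(\det S_2^J)\ne0$ and all $\chi(t_i)\ne1$.

Regard $D=\det S_2^J$ as a Laurent polynomial in the $t_i$. With suitable lifts, the four entries at a crossing with over-strand in $L_i$ are $1,-t_i,t_i,-1$ in cyclic order. Their ratio is $-1$ across the under-strand and $-t_i^{\pm1}$ across the over-strand.

The graph joining crossings to adjacent regions is planar and bipartite, with one quadrilateral face for each edge of the diagram. Each such edge is an over-strand at one end and an under-strand at the other. So when all $t_i=-1$, the entries around every face have product $-1$. This is Kasteleyn's sign condition, and the two starred regions lie on a common face. Hence all terms of $\det S_2$ are equal when all $t_i=-1$; this is the familiar absence of cancellation for alternating diagrams. In particular $D(-1,\dots,-1)\ne0$.

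If the surgery is even, $t_i\mapsto-1$ is a character of $H$, and we are done. Otherwise consider the nonzero polynomial $D\prod_i(1-t_i)$. Its width in $t_i$ is at most one more than the number of crossings with over-strand in $L_i$. So any two of its exponents differ by a vector of length at most $c+n$. The kernel of $\Z^n\to H$ consists of the vectors $\Lambda y$ with $y_i\in q_i\Z$, and a nonzero one has length at least $\sigma\min q_i>c+n$. Thus the polynomial has nonzero image in $\Z[H]$, and some character does not vanish on it.
\end{pf}

\section{Floer homology of a signed graph}\label{sec:floer}

Let $\Gamma\subset Y$ be a connected graph which \emph{carries} $H$, meaning that $H_1(\Gamma)\to H$ is onto. Let $V$ be its set of vertices and $E\ne\emptyset$ its set of oriented edges. Let $X$ be the exterior of $\Gamma$ and $\alpha_e\subset\partial X$ the oriented meridian of $e$.

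Let $M$ be the double of $X$ along the complement in $\partial X$ of annular neighborhoods of the $\alpha_e$. It has a boundary torus $T_e$ for each edge. On $T_e$ let $\mu_e$ be the slope of $\alpha_e$, and let $\lambda_e$ be the double of an arc crossing the annulus. Filling along $\mu_e$ gives the manifold associated with $\Gamma-e$. Filling along every $\lambda_e$ gives the double $DX$, and the cores of these fillings are the curves $\alpha_e$.

We recall what we need from bordered Floer theory \cite{LOT,Za}. The torus algebra is generated by $\rho_1,\rho_2,\rho_3$, with $\rho_2\rho_1=\rho_3\rho_2=0$. Write $\rho_{12}=\rho_1\rho_2$. A nice bordered sutured diagram for $M$ gives a finite-dimensional differential module $\mathcal M$, with commuting actions of one torus algebra for each edge. Its homotopy type is an invariant, and gluing corresponds to the box tensor product $\boxtimes$. The equivalences in these two theorems respect the $\mathrm{Spin}^c$ gradings, so they lift to the covers and twisted coefficients used below. Each $T_e$ carries a base point. So a closed filling of $M$ yields $2^{|E|-1}$ copies of its Floer complex.

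Parametrize $T_e$ so that the fillings along $\mu_e$ and $\lambda_e$ have the type D structures
$$\delta v=\rho_{12}v\qquad\text{and}\qquad\delta a=(\rho_1+\rho_3)b$$
of \cite[\S11.2]{LOT}. The diagram for the second has two triangles. A new base point in one of them removes $\rho_1$ or $\rho_3$, and marks the core $\alpha_e$ as a knot. Counting that base point with a variable $t$ gives $\delta a=(\rho_1+t\rho_3)b$, and twists the coefficients by intersection with $\alpha_e$.

Each generator $x$ of $\mathcal M$ extends uniquely, by copies of $a$ and $b$, to a generator $x^\lambda$ for $DX$. Call $A\in\Z^E$ a \emph{height} of $x$ if
$$\langle c_1(x^\lambda),S\rangle=2\sum_eA_e\,(\alpha_e\cdot S)\quad\text{for all }S\in H_2(DX).$$
The differential and the actions of $\rho_1,\rho_3$ preserve heights. The action of $\rho_2$ at $e$ changes the $\mathrm{Spin}^c$ structure by $\pm[\alpha_e]$, because $\rho_{12}$ represents a generator of the homology of the $\lambda_e$ solid torus. Our parametrization is determined only up to $-I$. Choose it so that $\rho_2$ raises $A_e$ by one.

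Consider type D structures whose generators have integer degrees, raised by one by $\rho_2$ and preserved by $\rho_1,\rho_3$. Given one such structure $P_e$ for each edge, let $C(\Gamma;(P_e))$ be spanned by the generators $x\otimes\bigotimes_eu_e$ of the box tensor product for which $(\deg u_e)_e$ is a height of $x$. This is a complex. It preserves mapping cones and increasing unions in each $P_e$.

We use the following structures, where $n\in\Z$.
\begin{itemize}
\item $N_*$ has generators $v_n$ of degree $n$, with $\delta v_n=\rho_{12}v_{n+1}$.
\item $N_n$ has generators $a_j,b_j$ $(j\in\Z)$ of degree $n$, with $\delta a_j=\rho_1b_j+\rho_3b_{j+1}$. It is the twisted $\lambda$-filling.
\item $N_{n+1/2}$ has generators $a_j^+$ $(j\ge0)$ and $b_j^+$ $(j\ge1)$ of degree $n$, and $a_j^-,b_j^-$ $(j\le0)$ of degree $n+1$. We set $\delta a_j^\pm=\rho_1b_j^\pm+\rho_3b_{j+1}^\pm$ for $j\ne0$, and
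$$\delta a_0^+=\rho_3b_1^++\rho_{12}a_0^-,\qquad\delta a_0^-=\rho_1b_0^-.$$
\end{itemize}
Define $N_n\to N_{n-1/2}$ by $a_j\mapsto a_j^-$ and $b_j\mapsto b_j^-$ for $j\le0$. Define $N_n\to N_{n+1/2}$ by
$$a_j\mapsto a_j^+\ (j\ge0),\qquad b_j\mapsto b_j^+\ (j\ge1),\qquad b_0\mapsto\rho_2a_0^-.$$
All other generators go to zero. The relations $\rho_2\rho_1=\rho_3\rho_2=0$ show that these are chain maps. They give an exact sequence, split over the algebra,
\begin{equation}\label{eq:ses}
0\longrightarrow\bigoplus_nN_n\longrightarrow\bigoplus_nN_{n+1/2}\longrightarrow N_*\longrightarrow0,
\end{equation}
in which $v_n$ is the common image of the two generators $a_0^\pm$ of degree $n$. So $N_*$ is homotopy equivalent to the mapping cone $\mathcal N=\bigoplus_{z\in\frac12\Z}N_z$. The parts of $\mathcal N$ with $z>0$ and $z<0$ are substructures $N_+$ and $N_-$, and the quotient by both is $N_0$.

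For a \emph{sign vector} $s\in\{+,0,-\}^E$, let $\HH(\Gamma,s)$ be the homology of $C(\Gamma;(N_{s(e)}))$.

\begin{lem}\label{edge}
Suppose that $\Gamma-e$ is connected, has an edge and carries $H$. Let $s$ be a sign vector on $\Gamma-e$.
\begin{enumerate}
\item If $\HH(\Gamma-e,s)\ne0$, then $\HH(\Gamma,s')\ne0$ for some extension $s'$ of $s$.
\item If this holds for exactly one extension, then $\HH(\Gamma-e,s)\ne0$.
\end{enumerate}
\end{lem}

\begin{pf}
By \eqref{eq:ses} it suffices to show that putting $N_*$ at $e$ gives two copies of the complex of $\Gamma-e$. This follows from the pairing theorem once we compare heights.

Let $M'$ be $M$ filled along $\lambda_f$ for all $f\ne e$. Some null-homologous cycle of $\Gamma$ runs once over $e$. Doubling a surface which it bounds shows that $\lambda_e$ bounds in $M'$. Hence
$$H_2(M'(\mu_e))=H_2(M'),\qquad H_2(M'(\lambda_e))=H_2(M')\oplus\Z.$$
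Classes in $H_2(M')$ impose the same conditions on the $A_f$ for both graphs. The extra class meets $\alpha_e$ once and determines $A_e$, which is an integer since $c_1$ is even. So heights for $\Gamma$ and $\Gamma-e$ correspond bijectively.
\end{pf}

A closed path in $\Gamma$ is \emph{increasing} if it crosses edges of sign $+$ only forwards, crosses edges of sign $-$ only backwards, and crosses at least one edge of nonzero sign.

\begin{lem}\label{disk}
If the boundary of a properly embedded disk in $X$ follows an increasing path, then $\HH(\Gamma,s)=0$.
\end{lem}

\begin{pf}
Call $\delta a=\rho_3b$ in degree $n$, and $\delta a=\rho_1b$ in degree $n+1$, the \emph{knot modules of level} $n+\frac12$. Say that $N_n$ has level $n$. The structure $N_{n+1/2}$ is an increasing union of substructures whose successive quotients are knot modules of level $n+\frac12$. Indeed, add the pairs $(a_{-j}^-,b_{-j}^-)$ and $(a_j^+,b_{j+1}^+)$ for $j=0,1,2,\dots$ in turn. So we may assume that each edge carries one knot module or one $N_n$, whose level $z_e$ has sign $s(e)$.

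The complex is now a summand of a twisted sutured Floer complex of $DX$ with the marked cores removed. Let $c_1$ denote the symmetric class, obtained by averaging over the two base points of each marked core. We claim that on this summand
\begin{equation}\label{eq:level}
\langle c_1,S\rangle=2\sum_ez_e\,(\alpha_e\cdot S).
\end{equation}
Moving a base point into one of the two triangles changes the $\mathrm{Spin}^c$ structure by $\pm[\alpha_e]$, with opposite signs for the two. So the knot modules in degree $n$ contribute $n\pm\frac12$, and only a universal sign needs checking.

We check it on the exterior of the figure-eight knot. There the class of top height $1$ in $\widehat{HFK}$ is hit by a differential of length one. So it lies in the image of $\rho_{12}$ and is killed by $\rho_1$. Hence $\delta a=\rho_1b$ in degree $1$ gives nonzero homology. As the genus is one, it must contribute $\frac12$ rather than $\frac32$. This proves \eqref{eq:level}.

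Let $S\subset DX$ be the double of the disk, and let $m$ be the number of its intersections with marked cores. Orient $S$ so that all terms in \eqref{eq:level} are nonnegative. Then $\langle c_1,S\rangle\ge m$ and $\langle c_1,S\rangle>0$.

If $m=0$, then $S$ is a sphere on which $c_1$ is nonzero, so the homology vanishes. If $m>0$, the punctured sphere has Euler characteristic $2-m$ and its boundary is parallel to the sutures. By the adjunction inequality \cite[Theorem 4.1]{Ju10}, the homology vanishes unless $|\langle c_1,S\rangle|\le m-2$. In both cases there is an admissible diagram with no generators in the excluded $\mathrm{Spin}^c$ structures, so the vanishing also holds with twisted coefficients.
\end{pf}

\section{Choice of signs}\label{sec:opt}

In this section $\Gamma$ is the 1-skeleton of $\TT$, for any cell decomposition of $Y$. Its exterior $X$ is a handlebody. Put $k=|V|-1$ and $\nu=2^{|E|-1}$. Write $\partial:\R^E\to\R^V$ for the boundary and $d:\R^V\to\R^E$ for the coboundary.

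\begin{prop}\label{opt}
Suppose that $Y$ is not an L-space, and let $\varphi\in\R^E$ be nonnegative. Then there is $s\in\{0,+\}^E$, not identically zero, such that
\begin{enumerate}
\item $\HH(\Gamma,s)\ne0$;
\item the edges of sign $0$ connect all the vertices;
\item these edges support a nonnegative $\psi\in\R^E$ with $\partial\psi=\partial\varphi$.
\end{enumerate}
\end{prop}

Give $\R^E$ the cubical structure with vertices $\Z^E$, and label each cube by its center $z\in(\frac12\Z)^E$. Put $\CC_z=C(\Gamma;(N_{z_e}))$. The maps $N_n\to N_{n\pm1/2}$ induce commuting chain maps from each cube to the cubes having it as a face. Thus $\CC$ is a cellular sheaf of complexes on $\R^E$. Its compactly supported cochain complex is
$$\mathrm{Tot}=C(\Gamma;(\mathcal N,\dots,\mathcal N)).$$
Its compactly supported cohomology on the set of points with sign vector $s$ is $\HH(\Gamma,s)$.

Since $b_1(Y)=0$, the relations among the $\alpha_e$ in $H_1(X)$ are the coboundaries. So the heights of a generator, if there are any, form a coset of $K=d\Z^V\cong\Z^k$. The lattice $K$ acts on $\CC$ by translation, with finitely many orbits of nonzero stalks. Hence $\CC$ descends to a compactly supported sheaf on $Q=\R^E/K$. The ring $H^*(Q;\F)=H^*(T^k;\F)$ acts on $H^*(Q;\CC)$. Let $u\in H^k(Q;\F)$ be the generator.

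\begin{lem}\label{big}
Multiplication by $u$ on $H^*(Q;\CC)$ has rank at least $\nu\dim\HF(Y)$.
\end{lem}

\begin{pf}
Let $R=\F[K]=\F[\tau_1^{\pm1},\dots,\tau_k^{\pm1}]$. By \eqref{eq:ses}, $\mathrm{Tot}$ is homotopy equivalent over $R$ to the complex with $N_*$ at every edge. Filling all the $\mu_e$ gives
$$Z=Y\,\#\,{-Y}\,\#\,k(S^1\times S^2).$$
The spheres around the vertices generate $H_2(Z)$. The periodic domain of the sphere around $w\in V$ changes the height by $\pm d1_w$. So we have the totally twisted complex of $Z$, restricted to the generators which have heights.

The group $H_1(DX)=H_1(X)$ is free. So $x$ has a height exactly when $c_1(x^\lambda)/2$ vanishes in $H_1(X)/\langle\alpha_e\rangle=H$. This class is an affine function of the $\mathrm{Spin}^c$ structure of $x$ on $Z$. Its linear part is the folding map $H_1(Z)\to H$, which is an isomorphism on $H_1(-Y)$. Therefore each $\mathfrak s\in\mathrm{Spin}^c(Y)$ has exactly one partner $\mathfrak s'\in\mathrm{Spin}^c(-Y)$ for which the torsion structure $\mathfrak s\#\mathfrak s'$ on $Z$ has heights.

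By the connected sum formula,
$$\mathrm{Tot}\simeq U\otimes\bigotimes_{i=1}^k\bigl(\F[\tau_i^{\pm1}]\xrightarrow{1+\tau_i}\F[\tau_i^{\pm1}]\bigr),\qquad U=\F^\nu\otimes\bigoplus_{\mathfrak s}\HF(Y,\mathfrak s)\otimes\HF(-Y,\mathfrak s').$$
The cochain complex of $Q$ is $\mathrm{Tot}\otimes_R\F$, and cup product is the natural action of $H^*(T^k;\F)=\mathrm{Ext}_R^*(\F,\F)$ on its homology. So $H^*(Q;\CC)$ is the free module $U\otimes H^*(T^k;\F)$, and the rank in question is $\dim U$. Finally, every $\HF(-Y,\mathfrak s')$ is nonzero.
\end{pf}

\begin{lem}\label{small}
The restriction from $H^*(Q;\CC)$ to the homology of the stalk $\CC_0$ at the origin has rank at most $\nu|H|$.
\end{lem}

\begin{pf}
The stalk is the Floer complex of $DX$, a connected sum of copies of $S^1\times S^2$, in the torsion $\mathrm{Spin}^c$ structure. Its coefficients are $\F[\Z^E]$, twisted by intersection with the $\alpha_e$. This intersection identifies $H_2(DX)$ with the lattice $B\subset\Z^E$ of cycles in $\Gamma$ which are null-homologous in $Y$. So the homology of the stalk is $\F^\nu\otimes\F[\Z^E/B]$. We cut it down by a grading.

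Give $a_j,b_j,a_j^\pm,b_j^\pm$ the index $j$, and give $v_n$ the index $0$. In all our structures and maps, $\rho_3$ raises the index by one and $\rho_1,\rho_2$ preserve it.

Up to a common sign, the $\rho_3$-multiplicities of a periodic domain for $M$ are the $\lambda_e$-coefficients of the boundary of a surface in $M$. Intersecting with the punctured spheres around the vertices shows that they form a cycle in $\Gamma$. So on each class of generators of $\mathcal M$ joined by domains there is a function $g$ to $\Z^V$ which changes along a domain by $\partial$ of its vector of $\rho_3$-multiplicities. The differentials and restriction maps preserve the class of $x$ and the grading $g(x)-\partial\bigl((j_e)_e\bigr)$.

On generators for $Z$, the function $g$ records the values of $c_1/2$ on the spheres around the vertices, up to sign and an additive constant. These values are zero on the Floer homology of $Z$. So, in each class, $H^*(Q;\CC)$ lies in a single grading.

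The homology of $\CC_0$ lies in a single class, and it is graded by $\partial:\Z^E/B\to\Z^V$. The kernel of this map is $H_1(\Gamma)/B=H$. So each grading has dimension at most $\nu|H|$.
\end{pf}

\noindent{\it Proof of Proposition \ref{opt}:}\quad
There are finitely many sign vectors, and for each of them (3) is a closed condition on $\varphi$. So we may assume that $\varphi$ is strictly positive, and that $\partial\varphi$ has nonzero sum on every nonempty proper subset of $V$. Then the support of any $\psi$ with $\partial\psi=\partial\varphi$ connects all the vertices, and (3) implies (2).

For $z\in\R^E$, minimize $\langle\varphi,z'\rangle$ over the nonnegative $z'\in z+d\R^V$. Such points exist because $\Gamma$ has no directed cycle, and the minimum is attained because $\varphi>0$. By linear programming duality, $z'$ is a minimum if and only if its zero edges support a nonnegative $\psi$ with $\partial\psi=\partial\varphi$. Every other minimum then vanishes on the support of $\psi$ as well. So the minimum $z^*$ is unique, and it is a continuous piecewise linear function of $z$.

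The set $O$ of all these minima is a union of closed faces of the nonnegative orthant. It consists of the points whose sign vectors satisfy (3). The map $z\mapsto z-z^*$ commutes with translation by $d\R^V$. It descends to a piecewise linear homotopy equivalence
$$\pi:Q\longrightarrow d\R^V/K=T^k,$$
whose fiber over $0$ is a copy of $O$.

Suppose that $\xi\in H^*(Q;\CC)$ restricts to zero on $O$. Since $\CC$ is constructible with compact support, $\xi$ restricts to zero on the preimage of a small neighborhood of $0$. The class $u$ is represented by a cocycle supported in that preimage. Hence $u\xi=0$. By Lemma \ref{big}, restriction to $O$ therefore has rank at least $\nu\dim\HF(Y)>\nu|H|$.

If $\HH(\Gamma,s)=0$ for every nonzero $s$ satisfying (3), then restriction from $O$ to the origin is an isomorphism on cohomology. This contradicts Lemma \ref{small}.
\hfill$\Box$\vskip12pt

\section{Construction of a lamination}\label{sec:lam}

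The vertices of each simplex of $\TT$ are ordered by dimension. Call a normal disk \emph{monotone} if it separates an initial segment of the vertices from the rest, and co-orient it towards the later ones.

\begin{prop}\label{lam}
Let $\Gamma$ be the 1-skeleton of $\TT$, and suppose that $s\in\{0,+\}^E$ satisfies $\HH(\Gamma,s)\ne0$. Then there is a lamination made of monotone normal disks which meets exactly the edges of sign $+$.
\end{prop}

\begin{pf}
Consider a triangle $x_0x_1x_2$. By Lemma \ref{disk}, $x_0x_2$ has sign $0$ if and only if both other edges do. Otherwise call $x_0x_2$ and $x_0x_1x_2$ the two \emph{sides} of the triangle. An edge of sign $0$ is regarded instead as its bottom or its top.

We add finitely many \emph{marked points} to the positive edges, starting with their ends. We also add disjoint \emph{level arcs} to the triangles, each joining marked points on the two sides. Every new marked point will be created together with a level arc leading to an older one, and we enlarge the ball around a vertex to contain that arc. Give sign $0$ to the other level arcs and to the zero edges of $\TT$. Give sign $+$ to the segments between consecutive marked points, oriented upwards. This is a signed graph with the same number of vertices, and we shall keep its group $\HH$ nonzero.

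Let $m$ be a marked point in the interior of a side of a triangle, with no level arc at $m$ in that triangle. The level arcs cut the triangle into strips, and $m$ lies on one side of a strip. Let $w_0,\dots,w_l$ be the marked points on the other side of the strip, in increasing order. Add disjoint diagonals $f_i$ from $m$ to $w_i$. By Lemma \ref{edge}(1) we can give them signs so that $\HH\ne0$.

Apply Lemma \ref{disk} to the pieces of the strip. It shows that $f_0$ has sign $-$ and $f_l$ has sign $+$. It also shows that the sequence of signs is nondecreasing, with at most one $0$. There are two cases.
\begin{enumerate}
\item Some $f_i$ has sign $0$. Keep it as a level arc, and delete the other diagonals, starting from the outermost.
\item Some $f_i$ has sign $-$ and $f_{i+1}$ has sign $+$. Delete the other diagonals in the same way, and then delete the segment $w_iw_{i+1}$. Now push the ball containing $m$ across the triangle $mw_iw_{i+1}$. This isotopy turns $f_i$ and $f_{i+1}$ into the two halves of $w_iw_{i+1}$. We have created a new marked point, joined to $m$ by a level arc.
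\end{enumerate}
Each edge that we delete lies on a triangle whose other two edges force its sign, by Lemma \ref{disk}. So Lemma \ref{edge}(2) shows that $\HH$ remains nonzero.

Repeat this so that every marked point is eventually treated in every adjacent triangle. In the limit each positive edge $e$ has a countable ordered set $X_e$ of marked points. For a zero edge let $X_e$ be a single point. In each triangle the level arcs give an isomorphism of ordered sets
$$X_{02}\cong X_{01}\vee X_{12},$$
where $\vee$ identifies the last point of one set with the first point of the next.

In a tetrahedron we obtain two isomorphisms from $X_{01}\vee X_{12}\vee X_{23}$ to $X_{03}$. Suppose that they differ. Then, at some finite stage, two different points of the edge $x_0x_3$ are joined by level arcs and zero edges on the boundary of the abstract tetrahedron. Closing up along $x_0x_3$ gives an increasing path, and we can extract from it a simple increasing path on this boundary sphere. It bounds a disk inside the tetrahedron. The disk misses the graph, which lies in the 2-skeleton. This contradicts Lemma \ref{disk}, so the two isomorphisms agree.

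Let $I_e$ be the set of nonempty proper initial segments of $X_e$. It is compact, metrizable and totally disconnected in the order topology, and it is empty exactly when $s(e)=0$. Embed it in the interior of $e$, preserving order. We have isomorphisms $I_{02}\cong I_{01}\sqcup I_{12}$ in the triangles, and they are compatible in each tetrahedron. They define families of normal arcs, which close up and bound three families of parallel monotone disks in each tetrahedron. Their union is the required lamination.
\end{pf}

\section{Taut foliation}\label{sec:fol}

Suppose now that $Y$ is not an L-space and that the cell decomposition is cancellation-free. Let $\varphi$ be the sum of the edges in a matching, and take $s$ and $\psi$ from Proposition \ref{opt}. The lamination of Proposition \ref{lam} is nonempty. Let $\LL$ be a minimal sublamination of it. Then $\LL$ is connected and co-oriented. Let $J$ be the set of edges which miss $\LL$. It contains all the edges of sign $0$.

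\begin{lem}\label{noncompact}
The lamination $\LL$ has no compact leaf.
\end{lem}

\begin{pf}
A compact leaf crosses edges only positively, so its intersection numbers with the edges form a nonzero cocycle. As $b_1(Y)=0$, this is $dh$ for some function $h$ on $V$. It vanishes on $J$, which connects all the vertices. So $h$ is constant, a contradiction.
\end{pf}

\begin{lem}\label{match}
The set $J$ contains a matching.
\end{lem}

\begin{pf}
Regard $\psi$ as a flow on $J$. In each $S_d$, every cell of dimension $d-1$ supplies one unit and every cell of dimension $d$ absorbs one unit. The 1-cells of $S_1$ can receive flow only from the 0-cells, so they use up the whole supply of the 0-cells and pass nothing on. Likewise the 2-cells of $S_3$ meet the whole demand of the 3-cells and receive nothing. The remaining flow goes directly from the 1-cells of $S_2$ to the 2-cells of $S_2$. Thus $\psi$ gives a doubly stochastic matrix in each of the three blocks. Birkhoff's theorem gives a matching in its support.
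\end{pf}

Choose $\chi$ satisfying \eqref{eq:det}. Let $\widehat Y$ be $Y$ cut open along $\LL$, and let $\partial_-\widehat Y$ be the part of its boundary where the co-orientation points inwards.

\begin{lem}\label{acyclic}
We have $H_*(\widehat Y,\partial_-\widehat Y;\mathbb C_\chi)=0$.
\end{lem}

\begin{pf}
The lamination cuts each simplex $x_0\cdots x_j$ into slabs. Consider a slab relative to its lower face and its intersection with the boundary of the simplex. If the slab has an upper face, this pair is acyclic. The top slab has no upper face, and it counts as a $j$-cell. It meets every face containing $x_j$, and it meets the face $x_0\cdots x_{j-1}$ exactly when $x_{j-1}x_j\in J$.

Filter by the skeleta of $\TT$. We find that the homology is that of the twisted simplicial complex of $Y$, with the last face of a simplex omitted from its boundary unless its last edge is in $J$.

Now filter this complex by the dimension of the last vertex. The simplices whose last vertex is a given cell form the chain complex of that cell relative to its boundary. So the homology is that of the twisted cellular complex with differentials $\chi(\partial_d^J)$. By \eqref{eq:det}, the rank of $\chi(\partial_d^J)$ is at least the size of $S_d$. The number of $d$-cells is the sum of the sizes of $S_d$ and $S_{d+1}$, where $S_0$ and $S_4$ are empty. Hence the complex is exact.
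\end{pf}

We use three results on sutured manifolds.
\begin{itemize}
\item The Euler characteristic of $SFH(G)$, for a connected balanced sutured manifold $G$, is the determinant over $\Z[H_1(G)]$ of the boundary matrix of a handle decomposition of $(G,R_-)$ with only 1-handles and 2-handles \cite{FJR}.
\item An irreducible balanced sutured manifold with nonzero $SFH$ is taut. Also $SFH(G\#Y')=SFH(G)\otimes\HF(Y')$ for closed $Y'$ \cite{Ju06}.
\item A connected taut sutured manifold with nonempty annular sutures has a co-oriented foliation which is tangent to $R_\pm$ and transverse to the sutures, with no Reeb annulus there. Every leaf meets a closed transversal or a transverse arc with ends on $R_\pm$ \cite[Theorems 4.2 and 5.1]{Ga}.
\end{itemize}

\vskip6pt
\noindent{\it Proof of Theorem \ref{criterion}:}\quad
All but finitely many slabs lie between parallel normal disks. So $\widehat Y$ is the union of a compact sutured manifold $G$ and a product $W\times[0,1]$, glued along the sutures of $G$. Absorb the compact components of $W$ into $G$. By Lemma \ref{noncompact}, $R_\pm(G)$ has no closed component. By Lemma \ref{acyclic} and excision,
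$$H_*(G,R_-;\mathbb C_\chi)=0.$$
It follows that $R_-$ and $R_+$ have the same Euler characteristic in each component of $G$. So $G$ is balanced. The determinant above is nonzero at $\chi$, and hence each component of $G$ has nonzero $SFH$.

A sphere in $G$ separates $Y$, and the connected set $\LL$ lies on one side of it. So the other side lies in $G$. Replacing finitely many such sides by balls, we obtain a connected summand $Y_0$ of $Y$ which contains $\LL$, and in which $G$ has become irreducible. Its $SFH$ is still nonzero, so it is taut. Give it Gabai's foliation.

On each suture this foliation is the suspension of a homeomorphism of $[0,1]$. Each component of $W$ is noncompact and has finitely many boundary circles. So its fundamental group is free, with a basis containing the boundary loops. We can therefore extend the foliation over $W\times[0,1]$ as a flat bundle with the prescribed boundary holonomy. Together with $\LL$, this gives a co-oriented foliation of $Y_0$.

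We claim that it has no closed leaf. Leaves of $\LL$, and leaves meeting $W\times[0,1]$, are noncompact. A closed leaf inside $G$ would separate $Y_0$, with all of $\LL$ on one side. A transversal could cross it at most once. So it could meet neither a closed transversal nor a transverse arc with both ends on $\LL$. This contradicts the choice of foliation on $G$.

A leaf which meets no closed transversal is a torus \cite{Go}. Hence the foliation is taut. By Novikov's theorem, $Y_0$ is prime and is not $S^3$.
\hfill$\Box$\vskip12pt

\noindent{\it Proof of the Main Theorem:}\quad
An L-space has no co-orientable taut foliation by \cite{OS,Bo,KR}. Suppose that $Y$ is irreducible and is not an L-space. If $b_1(Y)>0$, it has such a foliation by \cite{Ga}. Otherwise apply Proposition \ref{alt} and Theorem \ref{criterion}.
\hfill$\Box$

\begin{thebibliography}{HRRW}

\bibitem[Bl]{Bl} R. Blair, \emph{Alternating augmentations of links}, J. Knot Theory Ramifications 18 (2009).

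\bibitem[Bo]{Bo} J. Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016).

\bibitem[BC]{BC} S. Boyer and A. Clay, \emph{Foliations, orders, representations, L-spaces and graph manifolds}, Adv. Math. 310 (2017).

\bibitem[BGW]{BGW} S. Boyer, C. Gordon and L. Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).

\bibitem[CD]{CD} D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).

\bibitem[Du]{Du} N. Dunfield, \emph{Floer homology, group orderability, and taut foliations of hyperbolic 3-manifolds}, Geom. Topol. 24 (2020).

\bibitem[FJR]{FJR} S. Friedl, A. Juh\'asz and J. Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. 4 (2011).

\bibitem[FK]{FK} S. Friedl and T. Kim, \emph{Taut sutured manifolds and twisted homology}, Math. Res. Lett. 20 (2013).

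\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Go]{Go} S. Goodman, \emph{Closed leaves in foliated 3-manifolds}, Comment. Math. Helv. 50 (1975).

\bibitem[HRRW]{HRRW} J. Hanselman, J. Rasmussen, S. Rasmussen and L. Watson, \emph{L-spaces, taut foliations, and graph manifolds}, Compos. Math. 156 (2020).

\bibitem[HRW]{HRW} J. Hanselman, J. Rasmussen and L. Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Ju06]{Ju06} A. Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).

\bibitem[Ju10]{Ju10} A. Juh\'asz, \emph{The sutured Floer homology polytope and taut depth-one foliations}, Geom. Topol. 14 (2010).

\bibitem[Ju15]{Ju15} A. Juh\'asz, \emph{A survey of Heegaard Floer homology}, in New ideas in low dimensional topology, World Scientific, 2015.

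\bibitem[Jun]{Jun} J. Jun, \emph{$(-2,3,7)$-pretzel knot and Reebless foliation}, Topology Appl. 145 (2004).

\bibitem[Ka]{Ka} L. Kauffman, \emph{Formal knot theory}, Princeton University Press, 1983.

\bibitem[KR]{KR} W. Kazez and R. Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).

\bibitem[LL]{LL} A. Levine and S. Lewallen, \emph{Strong L-spaces and left-orderability}, Math. Res. Lett. 19 (2012).

\bibitem[Li]{Li} T. Li, \emph{Taut foliations of 3-manifolds with Heegaard genus two}, arXiv:2202.00737.

\bibitem[LOT]{LOT} R. Lipshitz, P. Ozsv\'ath and D. Thurston, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem[LN]{LN} Q. Lyu and Z. Nie, \emph{L-space surgeries on $(1,1)$-knots in $S^1\times S^2$}, arXiv:2608.30925.

\bibitem[MZ]{MZ} T. Massoni and J. Zung, \emph{Ziggurats, taut foliations, and contact structures}, arXiv:2608.30031.

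\bibitem[No]{No} S. Novikov, \emph{Topology of foliations}, Trans. Moscow Math. Soc. 14 (1965).

\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).

\bibitem[Ro]{Ro} R. Roberts, \emph{Constructing taut foliations}, Comment. Math. Helv. 70 (1995).

\bibitem[RSS]{RSS} R. Roberts, J. Shareshian and M. Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Sa]{Sa} D. Santoro, \emph{L-spaces, taut foliations and fibered hyperbolic two-bridge links}, arXiv:2304.14914.

\bibitem[SZ]{SZ} D. Santoro and H. Zhou, \emph{On L-space surgeries on two-bridge links}, arXiv:2606.27145.

\bibitem[Tu]{Tu} V. Turaev, \emph{Introduction to combinatorial torsions}, Birkh\"auser, 2001.

\bibitem[Za]{Za} R. Zarev, \emph{Bordered Floer homology for sutured manifolds}, arXiv:0908.1106.

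\end{thebibliography}

\end{document}
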